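\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[letterpaper,margin=1.3in]{geometry}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp bootstrap of conjugacies]{Sharp Bootstrap of Conjugacies on Nilmanifolds and Homogeneous Spaces}
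\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly how much regularity forces a conjugacy between an ergodic nilmanifold automorphism and a $C^\infty$ diffeomorphism to be $C^\infty$. There is an explicit ratio $\kappa\ge1$ of two Lyapunov exponents such that all $C^r$ conjugacies are smooth if and only if $r>\kappa$, or $r=\kappa$ is an integer. In particular, we prove the conjectured $C^1\Rightarrow C^\infty$ bootstrap on nilmanifolds, under an irreducibility condition which is also necessary. Under this condition even a bi-Lipschitz conjugacy is smooth.

We also find the critical regularity for every exponentially mixing affine map of a compact homogeneous space. The results are global, and they allow neutral directions and Jordan blocks.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\X=G/\Gamma$, where $G$ is a nontrivial connected Lie group and $\Gamma$ is a cocompact lattice, and let $\varrho$ be the Haar probability measure on $\X$. A map $a:\X\to\X$ is \emph{affine} if $a(g\Gamma)=g_0\tau(g)\Gamma$, where $g_0\in G$ and $\tau$ is an automorphism of $G$ with $\tau(\Gamma)=\Gamma$. Such a map preserves $\varrho$ and satisfies
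\[
a(gx)=\sigma(g)\,a(x),\qquad\text{where }\ \sigma(g)=g_0\tau(g)g_0^{-1}.
\]
Its linear part $A=d\sigma$ acts on $\g=\mathrm{Lie}(G)$. We write $\g=\bigoplus_\chi\g_\chi$, where $\g_\chi$ is the sum of the generalized eigenspaces for the eigenvalues of modulus $e^\chi$. The numbers $\chi$ which occur are the Lyapunov exponents of $a$, and the extreme ones are denoted by $\chi_{\max}$ and $\chi_{\min}$. Our main example is an automorphism of a nilmanifold, that is, $G=N$ is simply connected and nilpotent and $g_0=e$.

We use the following terminology.
\begin{itemize}
\item The map $a$ is \emph{exponentially mixing} if there are $C,\eta>0$ and $s\in\NN$ such that for all $\xi,\psi\in C^\infty(\X)$ and $n\ge0$,
\begin{equation}\label{eq:mix}
\Big|\int(\xi\circ a^n)\,\psi\,d\varrho-\int\xi\,d\varrho\int\psi\,d\varrho\Big|\le Ce^{-\eta n}\norm{\xi}_{C^s}\norm{\psi}_{C^s}.
\end{equation}
\item A \emph{conjugacy} of $a$ is a bi-Lipschitz homeomorphism $h$ from $\X$ onto a closed $C^\infty$ manifold $M$ such that
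\[
f=h\circ a\circ h^{-1}\quad\text{is a $C^\infty$ diffeomorphism of $M$.}
\]
It is a \emph{$C^r$ conjugacy}, for real $r\ge1$, if $h$ is $C^r$. It is a \emph{$C^{k-1,1}$ conjugacy} if $h$ has Lipschitz derivatives of order $k-1$. It is \emph{smooth} if $h$ is a $C^\infty$ diffeomorphism.
\end{itemize}
We never assume that $f$ is close to $a$.

\subsection{Background, previous results, and difficulties}

The smooth classification of a hyperbolic system usually has two stages. First one shows that matching of dynamical data makes a conjugacy $C^1$; see \cite{W2} for recent progress on tori. Then one tries to pass from $C^1$ to $C^\infty$. This paper is about the second stage.

On $\TT^2$ the second stage always succeeds, but de la Llave \cite{dlL} found reducible automorphisms of $\TT^4$ with conjugacies that are $C^k$ and not $C^{k+1}$. Gogolev \cite{Go} proved the bootstrap near automorphisms of $\TT^3$ with real spectrum and conjectured it for irreducible ones in all dimensions. Kalinin, Sadovskaya and Wang proved this, first locally \cite{KSW1} and then globally \cite{KSW2}, where they assume only very weak irreducibility. For partially hyperbolic toral automorphisms their theorem starts from a $C^{1+\text{H\"older}}$ conjugacy, and they leave open whether $C^1$ is enough. Gogolev and Rodriguez Hertz \cite{GRH} have bootstrap results for pinched symplectic and contact Anosov systems. On nilmanifolds, DeWitt's rigidity theorem \cite{DW} stops at $C^{1+\text{H\"older}}$.

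For partially hyperbolic automorphisms of nilmanifolds, the implication $C^1\Rightarrow C^\infty$ under a suitable irreducibility hypothesis is a long-standing conjecture. It is a stated motivation for Wang's work on quantitative mixing \cite[Section 1.5]{W}, which names two obstacles. The derivative of the conjugacy is not known to be H\"older in the neutral directions. Moreover, the toral method solves twisted cohomological equations, so the mixing rate has to be weighed against the twist.

\subsection{The critical exponent}

Let $a$ be exponentially mixing. For $\chi>0$, the subalgebra $\bigoplus_{\chi'\ge\chi}\g_{\chi'}$ generates a connected subgroup $U_{\ge\chi}$. The full unstable subgroup acts ergodically on $\X$ (Lemma \ref{le:mix}), so we may define
\begin{equation}\label{eq:kappa}
\begin{gathered}
\beta(a)=\max\{\chi>0:\ U_{\ge\chi}\text{ acts ergodically on }\X\},\\
\kappa(a)=\max\Big\{\frac{\chi_{\max}}{\beta(a)},\ \frac{|\chi_{\min}|}{\beta(a^{-1})}\Big\}.
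\end{gathered}
\end{equation}
Thus $\kappa(a)\ge1$. Equality holds exactly when the fastest unstable subgroup and the fastest stable subgroup are both ergodic.

Ergodic automorphisms of nilmanifolds are exponentially mixing \cite{GS}, and for them $\kappa(a)$ is explicit. Let $\n=\mathrm{Lie}(N)$, and let $p_1,\dots,p_{k_0}$ be the irreducible factors over $\QQ$ of the characteristic polynomial of $A$ on $\n/[\n,\n]$. As in \cite{W}, let $\rho_{i,\max}>0$ and $\rho_{i,\min}<0$ be the extreme values of $\log|z|$ over the roots $z$ of $p_i$. By Lemma \ref{le:nil},
\begin{equation}\label{eq:kappanil}
\kappa(a)=\max_{1\le i\le k_0}\max\Big\{\frac{\chi_{\max}}{\rho_{i,\max}},\ \frac{\chi_{\min}}{\rho_{i,\min}}\Big\}.
\end{equation}
We call $a$ \emph{very weakly irreducible} if $\kappa(a)=1$. This means that every nontrivial toral factor of $a$ has the same largest and smallest exponents as $a$. On tori this is the definition of \cite{KSW2}.

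\subsection{Overview of the main results}

\subsubsection{The $C^1\Rightarrow C^\infty$ bootstrap on nilmanifolds}
Our first theorem proves the conjecture and identifies the exact irreducibility hypothesis.

\begin{theorem}\label{th:A}
Let $a$ be an ergodic automorphism of a compact nilmanifold. The following are equivalent:
\begin{enumerate}
\item $a$ is very weakly irreducible;
\item every $C^1$ conjugacy of $a$ is smooth;
\item every bi-Lipschitz conjugacy of $a$ is smooth.
\end{enumerate}
\end{theorem}

\begin{remark}(\emph{Comparison with previous results.})
The theorem is new already on tori. It removes the H\"older assumption from the partially hyperbolic theorem of \cite{KSW2}. Lipschitz conjugacies were treated in \cite{KSW1,KSW2} only for small perturbations of hyperbolic automorphisms.
\end{remark}

\begin{remark}(\emph{Examples.})
An ergodic automorphism of a Heisenberg nilmanifold is very weakly irreducible as soon as its toral part is irreducible. This covers all ergodic automorphisms of three-dimensional Heisenberg nilmanifolds.

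There are also non-toral Anosov examples. Take the six-dimensional nilmanifold given by the Heisenberg group over $\ZZ[\sqrt2]$, and the automorphism induced by the companion matrix of $t^2-Tt+1+\sqrt2$, with $T$ a large integer. The toral part has the irreducible characteristic polynomial $(t^2-Tt+1)^2-2$, whose roots have size comparable to $T^{\pm1}$. The eigenvalues on the center are $1\pm\sqrt2$.
\end{remark}

\subsubsection{The exact regularity for every ergodic automorphism}
Without irreducibility there is still a bootstrap, and we can say precisely where it begins.

\begin{theorem}\label{th:B}
Let $a$ be an ergodic automorphism of a compact nilmanifold and let $r\ge1$ be real. Every $C^r$ conjugacy of $a$ is smooth if and only if
\[
r>\kappa(a)\qquad\text{or}\qquad r=\kappa(a)\in\NN .
\]
\end{theorem}

\begin{remark}(\emph{Irreducibility on each layer is not enough.})
Let $N$ be the free two-step nilpotent group on three generators, and let $a$ be induced by the companion matrix of $t^3-t-1$. Then $a$ is Anosov, and $A$ is irreducible over $\QQ$ on both $\n/[\n,\n]$ and $[\n,\n]$. For some $c>0$, the exponents on these layers are $(2c,-c,-c)$ and $(c,c,-2c)$. Hence $\kappa(a)=2$. Every $C^2$ conjugacy is smooth, while a $C^{2-\epsilon}$ conjugacy need not be.
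\end{remark}

\subsubsection{Compact homogeneous spaces}
Apart from one endpoint, Theorems \ref{th:A} and \ref{th:B} are special cases of the next result.

\begin{theorem}\label{th:C}
Let $a$ be an exponentially mixing affine map of $\X=G/\Gamma$.
\begin{enumerate}
\item\label{it:boot} A conjugacy of $a$ is smooth if it is $C^r$ for some real $r>\kappa(a)$, or $C^{k-1,1}$ for some integer $k\ge\kappa(a)$.
\item\label{it:sharp} Suppose $\kappa(a)>1$. Arbitrarily $C^\infty$-close to $a$ there are $\varrho$-preserving $C^\infty$ diffeomorphisms which are $C^r$ conjugate to $a$ for all $1\le r<\kappa(a)$, but are not conjugate to $a$ by any $C^\infty$ diffeomorphism.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ss}
Let $G$ be semisimple with finite center and no compact factors, and let $\Gamma$ be an irreducible cocompact lattice. Let $a$ be the translation by an element $g_0$ such that $\Ad(g_0)$ has an eigenvalue off the unit circle. Then every bi-Lipschitz conjugacy of $a$ is smooth.
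\end{corollary}

\begin{remark}(\emph{Role of mixing.})
Mixing enters the proof of Theorem \ref{th:C}\eqref{it:boot} only through Lemma \ref{le:mix}, and any exponential rate will do. The proof solves no cohomological equation and uses no modulus of continuity for $Dh$. This is how it avoids the two obstacles described above.
\end{remark}

\section{Proof strategy: ideas and new ingredients}

We show that $h$ is uniformly smooth along the orbits of the unstable, stable and neutral subgroups. These are smooth foliations of $\X$, so elliptic regularity finishes the proof.

\subsection{Hyperbolic directions: working modulo polynomials}
Let $U$ be the unstable subgroup. We write the map $u\mapsto h(ux)$ in normal form coordinates for $f$, a tool used in rigidity theory since \cite{KaSp}, and prove that its components are polynomials on $U$. As in \cite{KSW2}, we treat the components from the slowest to the fastest. The idea that global properties of the fast foliation drive the bootstrap comes from \cite{Go,KSW2}, where it takes the form of a Diophantine estimate.

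The new step is to regard a component as a function \emph{modulo polynomials}, in the spirit of the templates of \cite{TZ}. Its integral against a measure $\mu$ which annihilates polynomials does not depend on a choice of origin in the leaf. So it defines a function $\xi_\mu$ on $\X$. A rescaling argument shows that, at the critical regularity, $\xi_\mu$ is invariant under $U_{\ge\beta(a)}$. By ergodicity it is constant. The component is then translation invariant modulo polynomials, and hence is itself a polynomial.

\subsection{Neutral directions: comparing two leaves}
Exponential mixing was played against slow growth of derivatives in \cite{FKS,KSW2}, for solutions of linear equations. We apply this principle directly to the nonlinear maps
\[
h(cx)\longmapsto h(cy),\qquad c\text{ in the neutral subgroup}.
\]
To approximate such a map we apply $f^{-n}$, jump to an exponentially close neutral leaf, and apply $f^n$. Mixing lets us choose the jump so that we land exponentially close to $h(y)$, while all derivatives of the composition grow only polynomially in $n$. Smoothness then follows from Campanato's criterion, which is also used along center leaves in \cite{Wi}. Taking $y$ in the leaf of $x$ gives a transitive local action by smooth maps. An averaging argument going back to Bochner and Montgomery \cite{BM} shows that $h$ is smooth along the leaf.

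\subsection{Sharpness}
We adapt de la Llave's skew products \cite{dlL}, perturbing the fastest direction by a function which only sees the exponents up to $\beta(a)$.

\section{Notations and preparative steps}

\subsection{Basic notations}
From now on $a$ is an exponentially mixing affine map, $d=\dim\X$ and $\beta=\beta(a)$. Note that $a^{-1}$ is exponentially mixing too. We identify $T_x\X$ with $\g$ by $Y\mapsto\frac{d}{dt}\big|_0\exp(tY)x$, and use the Riemannian metric given by an inner product on $\g$. Then $Da=A$, and
\begin{equation}\label{eq:A}
[\g_\chi,\g_{\chi'}]\subset\g_{\chi+\chi'},\qquad \norm{A^n|_{\g_\chi}}\le C(1+|n|)^de^{\chi n}\quad(n\in\ZZ).
\end{equation}
Let $0<\chi_1<\dots<\chi_\ell=\chi_{\max}$ be the positive exponents. Put
\[
\uu_i=\g_{\chi_i},\qquad \uu=\bigoplus_i\uu_i,\qquad \vv=\bigoplus_{\chi\ge\beta}\g_\chi .
\]
Then $\uu$ is nilpotent and $\vv$ is an ideal of $\uu$. Let $U$ be the simply connected group with Lie algebra $\uu$. It acts on $\X$ through $G$, and we keep the name $\sigma$ for its automorphism with derivative $A|_\uu$. A polynomial on $U$ is a polynomial in exponential coordinates.

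Constants $C$ may change from line to line, but never depend on base points or on the time $n$. A family of maps is \emph{uniformly smooth} if it is bounded in $C^m$ for every $m$.

\subsection{Two consequences of exponential mixing}

\begin{lemma}\label{le:mix}
\begin{enumerate}
\item\label{it:connect} There is $\theta>0$ such that for all large $n$ and all $x,y\in\X$, some $z\in\X$ satisfies $\dist(z,x)\le e^{-\theta n}$ and $\dist(a^nz,y)\le e^{-\theta n}$.
\item $U$ acts ergodically on $\X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\theta>0$ with $2(s+d)\theta<\eta$, and put $t=e^{-\theta n}$.

(1) Take nonnegative functions $\psi$ and $\xi$ of integral one, supported in the $t$-balls about $x$ and $y$, with $C^s$ norms at most $Ct^{-s-d}$. By \eqref{eq:mix}, $\int(\xi\circ a^n)\psi\,d\varrho>0$ for large $n$.

(2) We use Margulis's thickening argument. Fix a smooth probability density $\omega$ supported near $0$ in $\uu$. Let $\omega_t$ be a rescaled bump density on the $t$-ball of $\bigoplus_{\chi\le0}\g_\chi$. The image of $\omega_t\otimes\omega$ under $(Z,Y)\mapsto\exp(Z)\exp(Y)a^{-n}x$ has a density of $C^s$ norm at most $Ct^{-s-d}$. On the support of $\omega_t$ we have $|A^nZ|\le Cn^dt$. So for $\xi\in C^\infty(\X)$, \eqref{eq:mix} gives
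\[
\xi_n(x):=\int\xi(\exp(A^nY)x)\,\omega(Y)\,dY=\int\xi\,d\varrho+O(e^{-\eta n}t^{-s-d}+n^dt)
\]
uniformly in $x$. If $\psi\in L^2(\X)$ is $U$-invariant, then $\int\xi\psi=\int\xi_n\psi\to\int\xi\int\psi$. Hence $\psi$ is constant.
\end{proof}

\subsection{The critical exponent on a nilmanifold}

\begin{lemma}\label{le:nil}
If $a$ is an ergodic automorphism of a nilmanifold, then $\beta(a)=\min_i\rho_{i,\max}$. Consequently \eqref{eq:kappanil} holds.
\end{lemma}

\begin{proof}
Fix $\chi>0$, and let $E$ be the image of $\bigoplus_{\chi'\ge\chi}\g_{\chi'}$ in $\n/[\n,\n]$. If a nonzero rational functional vanishes on $E$, it gives a nonconstant $U_{\ge\chi}$-invariant character. If there is no such functional, then some vector of $E$ lies in no rational hyperplane, and $U_{\ge\chi}$ contains an ergodic flow by Green's theorem \cite{AGH}.

The rational functionals vanishing on $E$ form an $A^*$-invariant space. If it is nonzero, it contains a nonzero rational $m\in\ker p_i(A^*)$ for some $i$. Any such $m$ has minimal polynomial $p_i$. It is therefore a sum of nonzero eigenvectors, one for each root of $p_i$, and it vanishes on $E$ exactly when $\rho_{i,\max}<\chi$. Hence $U_{\ge\chi}$ is ergodic if and only if $\chi\le\min_i\rho_{i,\max}$. Applying this to $a^{-1}$ as well gives \eqref{eq:kappanil}.
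\end{proof}

\subsection{Two elementary lemmas}
The first lemma lets us work at the critical regularity in the presence of Jordan blocks.

\begin{lemma}\label{le:vanish}
Let $J$ be a linear map of a finite-dimensional space $V$ with all eigenvalues of modulus at least $1$. If $T\in L^1(\X,V)$ and $\norm{J^nT}_{L^1}\to0$ as $n\to\infty$, then $T=0$ almost everywhere.
\end{lemma}

\begin{proof}
Write $0\ne w\in V$ in a complex basis in which $J$ is upper triangular. Each application of $J$ multiplies the last nonzero coordinate by an eigenvalue. Hence $\inf_{n\ge0}|J^nw|>0$, and Fatou's lemma applies.
\end{proof}

The second is a form of Campanato's criterion.

\begin{lemma}\label{le:camp}
Let $\phi$ be a continuous function on a Euclidean ball $B(0,2r)$, with $|\phi|\le K$. Let $m\in\NN$ and $0<\delta_0<r$. Suppose that for all $t\in B(0,r)$ and $\delta\le\delta_0$ there is a polynomial $P$ of degree at most $m$ with $|\phi-P|\le K\delta^{m+1/2}$ on $B(t,\delta)$. Then $\phi$ is $C^m$ on $B(0,r)$, with norm at most $C_{m,\delta_0}K$.
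\end{lemma}

\begin{proof}
Let $\omega$ be a smooth function supported in the unit ball, of integral one, whose moments of orders $1,\dots,m$ vanish. Let $\omega_\delta$ be its rescalings. Convolution with $\omega_\delta-\omega_{\delta/2}$ annihilates $P$. So the derivatives of order at most $m$ of $\phi*(\omega_\delta-\omega_{\delta/2})$ are $O(K\delta^{1/2})$ on $B(0,r)$. Now sum over $\delta=2^{-j}\delta_0$.
\end{proof}

\section{Preliminaries on the invariant foliations of $f$}

In Sections 4--6, $h:\X\to M$ is a conjugacy of $a$ with bi-Lipschitz constant $L$, and $f=hah^{-1}$. We embed $M$ in some $\RR^\nu$ and give it the induced metric.

\subsection{The Lyapunov splitting}
Let $\X_0$ be the set of points where $h$ is differentiable. It is $a$-invariant, and it has full measure by Rademacher's theorem. For $x\in\X_0$,
\begin{equation}\label{eq:Dh}
\norm{(Dh_x)^{\pm1}}\le L,\qquad Df\circ Dh_x=Dh_{ax}\circ A .
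\end{equation}

\begin{lemma}\label{le:split}
There is a continuous $Df$-invariant splitting $TM=\bigoplus_\chi E^\chi$ such that $E^\chi_{h(x)}=Dh_x\,\g_\chi$ for $x\in\X_0$, and
\begin{equation}\label{eq:Df}
\norm{Df^n|_{E^\chi}}\le C(1+|n|)^de^{\chi n}\qquad(n\in\ZZ).
\end{equation}
A vector $w$ lies in $E^\chi$ if and only if $e^{-\chi n}|Df^nw|$ grows at most polynomially as $n\to\pm\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of pairs $(p,B)$, with $p\in M$ and $B:\g\to T_pM$ linear, such that
\[
L^{-1}|A^nY|\le|Df^n(BY)|\le L|A^nY|\qquad\text{for all }Y\in\g,\ n\in\ZZ .
\]
This set is compact, and it contains $(h(x),Dh_x)$ for $x\in\X_0$. Since $h(\X_0)$ is dense, $\mathcal B$ projects onto $M$. For $(p,B)\in\mathcal B$ the map $B$ is an isomorphism, and $B\g_\chi$ is the set of vectors with the stated growth. So $E^\chi_p:=B\g_\chi$ does not depend on $B$ and is invariant. It is continuous in $p$ by compactness of $\mathcal B$. Finally, \eqref{eq:Df} follows from \eqref{eq:A}.
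\end{proof}

\subsection{Normal forms on unstable leaves}
Write $E_i=E^{\chi_i}$ and $E^u=\bigoplus_iE_i$. By the unstable manifold theorem \cite{HPS}, $E^u$ is tangent to an invariant foliation $\cW^u$ with uniformly $C^\infty$ leaves. For small $Y\in\uu$, the points $f^{-n}h(x)$ and $f^{-n}h(\exp(Y)x)$ are within $C|Y|e^{-n\chi_1/2}$ of each other for all $n\ge0$. Hence $h(\exp(Y)x)$ lies in the local unstable leaf of $h(x)$. Iterating, we see that for $u$ in a compact subset of $U$, the point $h(ux)$ lies in a ball of uniformly bounded radius about $h(x)$ in $\cW^u(h(x))$.

Call a map $P:E^u_p\to E^u_q$ \emph{triangular} if its $i$-th component has the form
\[
P_i(t_1,\dots,t_\ell)=K_it_i+Q_i(t_1,\dots,t_{i-1}),\qquad t_j\in E_j,
\]
where $K_i$ is a linear isomorphism and $Q_i$ is a polynomial of degree at most $\chi_\ell/\chi_1$. We call the $K_i$ the \emph{diagonal blocks}. They multiply under composition.

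\begin{theorem}[\cite{GK,KS}; see {\cite[Theorem 4.6]{Ka}}]\label{th:NF}
There are $C^\infty$ diffeomorphisms $\cH_p:\cW^u(p)\to E^u_p$, $p\in M$, with $\cH_p(p)=0$ and $D_p\cH_p=\mathrm{Id}$, such that:
\begin{enumerate}
\item on leaf balls of fixed radius, $\cH_p$ depends continuously on $p$ in the $C^\infty$ topology;
\item $\cH_{fp}\circ f\circ\cH_p^{-1}$ is triangular;
\item $\cH_q\circ\cH_p^{-1}$ is triangular whenever $q\in\cW^u(p)$.
\end{enumerate}
\end{theorem}

The cited theorem applies to the contraction $f^{-1}|_{\cW^u}$, whose spectrum is arbitrarily narrow by \eqref{eq:Df}. It says that the maps in (2) and (3) are sub-resonance polynomials, up to a translation in (3). This means that a monomial of degree $s_j$ in each $t_j$ can occur in the $i$-th component only if $\sum_j s_j\chi_j\le\chi_i$. Such maps are triangular.

The diagonal blocks in (2) are $Df|_{E_i}$. Let $K^i_{p,q}$ be those in (3). They are the diagonal blocks of $(D_q\cH_p)^{-1}$. Hence they are continuous in $(p,q)$, and they tend uniformly to the identity as $q\to p$ in the leaf. Comparing diagonal blocks in the two factorizations of $\cH_{fq}\circ f\circ\cH_p^{-1}$ gives
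\begin{equation}\label{eq:K}
K^i_{fp,fq}\circ Df=Df\circ K^i_{p,q}.
\end{equation}

\subsection{Neutral leaves}\label{sec:leaves}
For $x\in\X$, let $\pi_x(q)$ be the orthogonal projection of $q-h(x)\in\RR^\nu$ to $E^0_{h(x)}$. For $Y\in\g_0$ put
\[
h_x(Y)=h(\exp(Y)x),\qquad j_x=\pi_x\circ h_x .
\]

\begin{lemma}\label{le:leaves}
There are $r_0,r_1>0$ with the following properties. The maps $j_x$ are uniformly bi-Lipschitz on $\{|Y|<r_0\}$, and their images contain $B(0,r_1)\subset E^0_{h(x)}$. The maps $\gamma_x=h_x\circ j_x^{-1}$ are uniformly smooth on $B(0,r_1)$.
\end{lemma}

\begin{proof}
Suppose $x_k\to x$ and $0\ne Y_k\to0$ in $\g_0$. Put $p_k=h(x_k)$ and $q_k=h_{x_k}(Y_k)$, and let $w$ be a limit of the unit vectors $(q_k-p_k)/|q_k-p_k|$. For fixed $n\in\ZZ$, along the corresponding subsequence,
\[
|Df^nw|=\lim_k\frac{\dist(f^np_k,f^nq_k)}{\dist(p_k,q_k)}\le L^2\norm{A^n|_{\g_0}} .
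\]
So $w\in E^0_{h(x)}$ by Lemma \ref{le:split}. By compactness, if $r_0$ is small, all chords of $h_x(\{|Y|\le r_0\})$ make an angle less than $\pi/4$ with $E^0_{h(x)}$. Hence $j_x$ is uniformly bi-Lipschitz. By invariance of domain its image contains a ball of uniform radius. The map $\gamma_x$ parametrizes a Lipschitz graph whose limiting chords lie in the continuous bundle $E^0$. This graph is therefore $C^1$ and tangent to $E^0$.

Thus $h$ carries the orbits of the neutral subgroup to an $f$-invariant foliation with $C^1$ leaves tangent to $E^0$. By \eqref{eq:Df}, $f$ is $m$-normally hyperbolic to this foliation for every $m$. The leaves of an $m$-normally hyperbolic foliation of a $C^m$ diffeomorphism are uniformly $C^m$ \cite[Section 6]{HPS}. This gives the last assertion.
\end{proof}

\section{The hyperbolic part: the conjugacy is polynomial on leaves}

\subsection{Main result}
For $x\in\X$ and $u\in U$ define
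\[
\Psi_x(u)=\cH_{h(x)}\big(h(ux)\big)\in E^u_{h(x)},
\]
and let $\Psi^i_x$ be the component in $E_i$. The map $\Psi$ is continuous in $(x,u)$. On compact subsets of $U$, the maps $\Psi_x$ have the regularity of $h$, with bounds uniform in $x$.

\begin{theorem}\label{th:unst}
Assume one of the following:
\begin{enumerate}
\item[(I)] $h$ is $C^r$ and $r\beta>\chi_{\max}$;
\item[(II)] $h$ is $C^{k-1,1}$, where $k\in\NN$ and $k\beta\ge\chi_{\max}$.
\end{enumerate}
Then $\Psi_x$ is a polynomial on $U$, of degree bounded independently of $x$. Consequently, the maps $Y\mapsto h(\exp(Y)x)$ are uniformly smooth near $0\in\uu$.
\end{theorem}

\subsection{Proof of Theorem \ref{th:unst}}
The second assertion follows from the first, since a locally bounded family of polynomials of bounded degree is uniformly smooth on compact sets, and $h(ux)=\cH_{h(x)}^{-1}\Psi_x(u)$.

We prove the first assertion for $\Psi^i_x$ by induction on $i$. Suppose that $\Psi^1_x,\dots,\Psi^{i-1}_x$ are polynomials of uniformly bounded degree. For $i=1$ this assumption is empty.

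Give the linear coordinates on $\uu_j$ the weight $\chi_j$. Let $\cP$ be the space of polynomials on $U$ of weighted degree at most $D$. It is finite-dimensional, contains the constants, and is invariant under $\sigma^{\pm1}$. It is also invariant under right translations, because the Baker--Campbell--Hausdorff formula respects the grading of $\uu$. We take $D$ so large that, for all $x$, the space $\cP$ contains every polynomial of degree at most $\chi_\ell/\chi_1$ in the coordinates of $\Psi^1_x,\dots,\Psi^{i-1}_x$.

Write $\equiv$ for equality of vector-valued functions of $u$ modulo functions with coordinates in $\cP$. Put $K_{x,v}=K^i_{h(x),h(vx)}$. Theorem \ref{th:NF} gives, for all $x\in\X$ and $v\in U$,
\begin{equation}\label{eq:Psi}
\Psi^i_{ax}(\sigma u)\equiv Df\,\Psi^i_x(u),\qquad \Psi^i_{vx}(u)\equiv K_{x,v}\Psi^i_x(uv).
\end{equation}

\smallskip
\noindent\emph{\textbf{Step 1}: Reduction to constant coefficients.}
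For $x\in\X_0$, let $B_x=Dh_x|_{\uu_i}$. This is an isomorphism onto the fiber of $E_i$ at $h(x)$. We claim that for every $v\in U$,
\begin{equation}\label{eq:hol}
K_{x,v}B_x=B_{vx}\qquad\text{for almost every }x.
\end{equation}
This is a simple instance of Ledrappier's invariance principle \cite{Le}; compare \cite[Theorem 2.1]{KSW1}. To prove it, set
\[
T_v(x)=B_{vx}^{-1}K_{x,v}B_x-\mathrm{Id}\in\mathrm{End}(\uu_i).
\]
Viewing $B_x$ as a map into $\RR^\nu$, we have
\[
\norm{T_v(x)}\le L\norm{K_{x,v}B_x-B_x}+L\norm{B_x-B_{vx}} .
\]
As $v\to e$, the first term tends to $0$ uniformly. The second tends to $0$ in $L^1(\X)$, by continuity of translations. On the other hand, \eqref{eq:Dh} and \eqref{eq:K} give
\[
A^{-n}T_v(x)A^n=T_{\sigma^{-n}v}(a^{-n}x).
\]
Since $\sigma^{-n}v\to e$, the left side tends to $0$ in $L^1$. The eigenvalues of $T\mapsto A^{-1}TA$ on $\mathrm{End}(\uu_i)$ have modulus one. So Lemma \ref{le:vanish} yields \eqref{eq:hol}.

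For $x\in\X_0$ put $\Phi_x=B_x^{-1}\Psi^i_x:U\to\uu_i$. These maps also have the regularity of $h$ on compact sets, uniformly in $x$. By \eqref{eq:Dh}, \eqref{eq:Psi} and \eqref{eq:hol},
\begin{equation}\label{eq:Phi}
\Phi_{ax}(\sigma u)\equiv A\Phi_x(u),\qquad \Phi_{vx}(u)\equiv\Phi_x(uv).
\end{equation}
The first relation holds for all $x\in\X_0$. For each $v$, the second holds for almost every $x$.

\smallskip
\noindent\emph{\textbf{Step 2}: Functions on $\X$.}
Let $\mathcal A$ be the space of signed measures on $U$ which have a smooth compactly supported density and annihilate $\cP$. For $\mu\in\mathcal A$ define
\[
F_\mu(x,w)=\int_U\Phi_x(uw)\,d\mu(u),\qquad \xi_\mu(x)=F_\mu(x,e).
\]
The function $\xi_\mu$ is bounded and measurable. Moving derivatives onto the density of $\mu$, we see that the maps $F_\mu(x,\cdot)$ are uniformly smooth on compact sets.

Let $\mu_n=(\sigma^{-n})_*\mu\in\mathcal A$. These measures have total mass zero and the same total variation as $\mu$, and their supports shrink to $e$. Since $\cP$ is invariant under right translations and $\sigma^{\pm1}$, the relations \eqref{eq:Phi} become exact identities:
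\begin{align}
F_{\mu_n}(x,w)&=A^{-n}F_\mu(a^nx,\sigma^nw),\label{eq:scale}\\
F_\mu(vx,w)&=F_\mu(x,wv).\label{eq:trans}
\end{align}
They hold for all $w$, and for the same $x$ as in \eqref{eq:Phi}. In particular, for each $v$ we have $\xi_\mu(vx)=F_\mu(x,v)$ for almost every $x$.

\smallskip
\noindent\emph{\textbf{Step 3}: $\xi_\mu$ is invariant under $\exp\vv$.}

\emph{Case} (I). Fix $Y\in\vv$ and an integer $k\ge r$. By \eqref{eq:scale},
\[
\sum_{j=0}^k(-1)^j\binom kjF_\mu(x,\exp jY)=A^n\int\sum_{j=0}^k(-1)^j\binom kj\Phi_{a^{-n}x}\big(u\exp(jA^{-n}Y)\big)\,d\mu_n(u).
\]
The integrand is a $k$-th difference of a $C^r$ function, so it is $O(|A^{-n}Y|^r)$. By \eqref{eq:A}, the right side is $O(n^Ce^{n(\chi_i-r\beta)})$, which tends to $0$. Hence the left side vanishes. If $R$ denotes the unitary operator $\xi\mapsto\xi(\exp(Y)\,\cdot\,)$, this says that $(\mathrm{Id}-R)^k\xi_\mu=0$. Since $\mathrm{Id}-R$ is normal, $R\xi_\mu=\xi_\mu$.

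\emph{Case} (II). Let $V$ be the space of homogeneous polynomial maps $\vv\to\uu_i$ of degree $k$. Define $S_\mu\in L^\infty(\X,V)$ by
\[
S_\mu(x)(Y)=\frac{d^k}{dt^k}\Big|_{t=0}F_\mu(x,\exp tY).
\]
Let $JS=A^{-1}\circ S\circ A$ for $S\in V$. The eigenvalues of $J$ have modulus at least $e^{k\beta-\chi_i}\ge1$. By \eqref{eq:scale},
\begin{equation}\label{eq:S}
S_{\mu_n}=J^nS_\mu\circ a^n .
\end{equation}

We show that $\norm{S_{\mu_n}}_{L^1}\to0$. For $Y\in\uu$ let $\widetilde Y$ be the corresponding left-invariant vector field on $U$. Since $\Phi_x$ is locally $C^{k-1,1}$, the weak derivatives $\Theta_x(u)(Y)=\widetilde Y^k\Phi_x(u)$ define $\Theta_x\in L^\infty_{\mathrm{loc}}(U,V)$, with local bounds uniform in $x$. We have $\exp(tY)v=v\exp(t\Ad(v^{-1})Y)$, and $\Ad(v^{-1})$ preserves the ideal $\vv$. So \eqref{eq:trans} gives, for almost every $(x,v)$,
\[
S_{\mu_n}(vx)(Y)=\Big(\int\Theta_x(uv)\,d\mu_n(u)\Big)\big(\Ad(v^{-1})Y\big).
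\]
Integrate the norm over $x\in\X$ and over $v$ in a compact neighborhood $\Omega$ of $e$. As $\varrho$ is $U$-invariant and $\mu_n$ has total mass zero, we get
\[
\norm{S_{\mu_n}}_{L^1}\le C\int_\X\bigg(\int_\Omega\Big|\int\big(\Theta_x(uv)-\Theta_x(v)\big)\,d\mu_n(u)\Big|\,dv\bigg)d\varrho(x).
\]
The expression in the outer parentheses is bounded uniformly in $x$ and $n$. For each $x$ it tends to $0$, by continuity of translations in $L^1_{\mathrm{loc}}(U)$. Dominated convergence gives $\norm{S_{\mu_n}}_{L^1}\to0$.

By \eqref{eq:S} and Lemma \ref{le:vanish}, $S_\mu=0$ almost everywhere. For $Y\in\vv$, consider the smooth curve
\[
t\longmapsto\xi_\mu(\exp(tY)\,\cdot\,)=F_\mu(\,\cdot\,,\exp tY)\in L^2(\X,\uu_i).
\]
Its $k$-th derivative vanishes at $t=0$, and hence at every $t$ by translation. So the curve is a bounded polynomial, and is therefore constant.

\smallskip
\noindent\emph{\textbf{Step 4}: $\Psi^i_x$ is a polynomial.}
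By the definition of $\beta$, the group $\exp\vv$ acts ergodically. So $\xi_\mu$ is constant almost everywhere, and in particular it is invariant under all of $U$. For each $v\in U$ we get $F_\mu(x,v)=F_\mu(x,e)$ for almost every $x$. Multiplying by $B_x$,
\[
\int_U\big(\Psi^i_x(uv)-\Psi^i_x(u)\big)\,d\mu(u)=0 .
\]
The left side is continuous in $x$. Hence this holds for \emph{all} $x\in\X$, $v\in U$ and $\mu\in\mathcal A$.

Let $\phi$ be a coordinate of $\Psi^i_x$. Since $\cP$ is finite-dimensional, a continuous function annihilated by $\mathcal A$ belongs to $\cP$. So $\phi(\,\cdot\,v)-\phi\in\cP$ for all $v$. Then $\RR\phi+\cP$ is a finite-dimensional right-invariant space of continuous functions. Hence $\phi$ is smooth, and $\widetilde Y\phi\in\cP$ for every $Y\in\uu$. As $\widetilde Y\phi$ is linear in $Y$,
\[
\phi(\exp Y)=\phi(e)+\int_0^1(\widetilde Y\phi)(\exp tY)\,dt
\]
is a polynomial in $Y$, of degree at most $1+\max_{P\in\cP}\deg P$. This closes the induction. \qed

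\section{The neutral part}

\subsection{Main result}
In this section we use only that $h$ is bi-Lipschitz. The value of $\kappa(a)$ plays no role.

\begin{theorem}\label{th:center}
The maps $h_x(Y)=h(\exp(Y)x)$, $x\in\X$, are uniformly smooth near $0\in\g_0$.
\end{theorem}

We keep the notation of Section \ref{sec:leaves}. For any two points $x,y\in\X$ define
\[
\phi_{x,y}=h_y\circ j_x^{-1}:\ B(0,r_1)\subset E^0_{h(x)}\longrightarrow M .
\]
This is the map $h(cx)\mapsto h(cy)$ written in the smooth chart $\gamma_x$.

\subsection{Comparing two neutral leaves}

\begin{lemma}\label{le:compare}
There is $r_2>0$ such that the maps $\phi_{x,y}$, $x,y\in\X$, are uniformly smooth on $B(0,r_2)$.
\end{lemma}

\begin{proof}
\emph{\textbf{Step 1}: Iterates along neutral leaves.}
For $n\in\ZZ$ put
\[
g_{x,n}=j_{a^nx}\circ A^n\circ j_x^{-1}=\pi_{a^nx}\circ f^n\circ\gamma_x .
\]
By \eqref{eq:A} and Lemma \ref{le:leaves}, there is $c_0>0$ such that $g_{x,n}$ is defined on the ball of radius $c_0(1+|n|)^{-d}$. There it is a composition $\varphi_{|n|}\circ\dots\circ\varphi_1$ of uniformly smooth maps of the form $g_{x',\pm1}$. Every consecutive part of this composition has derivative at most $C(1+|n|)^d$. For $m\ge2$, the chain rule gives
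\[
D^mg_{x,n}=\sum_{l=1}^{|n|}D(\varphi_{|n|}\circ\dots\circ\varphi_{l+1})\,R_l,
\]
where $R_l$ is a polynomial, with bounded coefficients, in the derivatives of $\varphi_{l-1}\circ\dots\circ\varphi_1$ of order less than $m$. By induction on $m$,
\begin{equation}\label{eq:poly}
\norm{g_{x,n}}_{C^m}\le C_m(1+|n|)^{C_m}.
\end{equation}

\emph{\textbf{Step 2}: Approximation at the origin.}
Fix $m\in\NN$. Constants may now depend on $m$. We claim that for all sufficiently small $\delta$ and all $x,y$ there is a smooth map $\widehat\phi$ on $B(0,\delta)$ with
\begin{equation}\label{eq:approx}
|\widehat\phi-\phi_{x,y}|\le C\delta^{m+1},\qquad \norm{\widehat\phi}_{C^{m+1}}\le C|\log\delta|^C .
\end{equation}
Let $n=\lceil(m+2)\theta^{-1}|\log\delta|\rceil$ and $x'=a^{-n}x$. By Lemma \ref{le:mix}\eqref{it:connect}, there is $z$ with
\[
\dist(z,x')\le\delta^{m+2},\qquad \dist(a^nz,y)\le\delta^{m+2}.
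\]
Define
\[
\widehat\phi=\gamma_{a^nz}\circ g_{z,n}\circ\pi_z\circ\gamma_{x'}\circ g_{x,-n}.
\]
Let $t=j_x(Y)$ with $|t|<\delta$. Then $\gamma_{x'}(g_{x,-n}(t))=h_{x'}(A^{-n}Y)$. Since $h$ is Lipschitz, $\pi_z$ sends this point to
\[
j_z(A^{-n}Y)+O(\delta^{m+2}).
\]
This vector has norm $O(n^d\delta)$, so for small $\delta$ it lies in the domain of $g_{z,n}$. Applying $\gamma_{a^nz}\circ g_{z,n}$, we obtain
\[
\widehat\phi(t)=h_{a^nz}(Y)+O(n^d\delta^{m+2})=h_y(Y)+O(n^d\delta^{m+2}).
\]
This proves the first estimate in \eqref{eq:approx}. The second follows from \eqref{eq:poly}.

\emph{\textbf{Step 3}: Approximation at every point.}
Fix $r_2<r_1/2$ small, independently of $m$. Let $t_0=j_x(Y_0)\in B(0,r_2)$ and $c=\exp Y_0$. On a ball of uniform radius about $t_0$,
\[
\phi_{x,y}=\phi_{cx,cy}\circ(\pi_{cx}\circ\gamma_x).
\]
Indeed, if $\gamma_x(t)=h(\exp(Y)cx)$ with $Y\in\g_0$ small, then both sides send $t$ to $h(\exp(Y)cy)$. The map $\pi_{cx}\circ\gamma_x$ is uniformly smooth and sends $t_0$ to $0$. We apply \eqref{eq:approx} to the pair $(cx,cy)$ and use Taylor's formula. It follows that on $B(t_0,\delta)$ the map $\phi_{x,y}$ differs from a polynomial of degree at most $m$ by no more than
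\[
C\delta^{m+1}|\log\delta|^C\le C'\delta^{m+1/2}.
\]
Lemma \ref{le:camp} now bounds the $C^m$ norm of $\phi_{x,y}$ on $B(0,r_2)$, uniformly in $x$ and $y$.
\end{proof}

\subsection{Proof of Theorem \ref{th:center}}
Let $G_0$ be the connected Lie subgroup with Lie algebra $\g_0$, equipped with a left Haar measure. Fix $x$, and write $\iota(c)=\pi_x(h(cx))$ for $c\in G_0$. For $b\in G_0$ near $e$ put $R_b=\pi_x\circ\phi_{x,bx}$. Then
\[
R_b(\iota(c))=\iota(cb)\qquad\text{for $c$ near $e$.}
\]
By Lemma \ref{le:compare}, the maps $R_b$ are uniformly smooth on $B(0,r_2)$. Since $h$ is Lipschitz, $R_b\to\mathrm{Id}$ in $C^0$ as $b\to e$, uniformly in $x$. By interpolation the convergence also holds in $C^1$ on $B(0,r_2/2)$.

We can therefore fix a smooth probability density $\omega$ on $G_0$, independent of $x$, with support so close to $e$ that $\norm{DR_b-\mathrm{Id}}\le\frac12$ on $B(0,r_2/2)$ for $b\in\operatorname{supp}\omega$. The average $R=\int R_b\,\omega(b)\,db$ satisfies the same bound. So it is a diffeomorphism from this ball onto its image, and $R$ and $R^{-1}$ are uniformly smooth. For $c$ near $e$,
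\[
R(\iota(c))=\int\iota(cb)\,\omega(b)\,db=\int\iota(b)\,\omega(c^{-1}b)\,db .
\]
The right side is uniformly smooth in $c$. Hence so is $\iota$, and so is $h_x(Y)=\gamma_x(\iota(\exp Y))$. \qed

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{th:C}\eqref{it:boot}}
Choose a basis $Y_1,\dots,Y_d$ of $\g$ with each $Y_j$ in some $\g_\chi$. By \eqref{eq:kappa}, Theorem \ref{th:unst} applies both to $(a,f)$ and to $(a^{-1},f^{-1})$. Together with Theorem \ref{th:center}, it shows that the curves $t\mapsto h(\exp(tY_j)x)$ are uniformly smooth. Hence, for every $m$, the distribution $\sum_jY_j^{2m}h$ belongs to $L^\infty(\X,\RR^\nu)$. The operator $\sum_jY_j^{2m}$ is elliptic, so $h$ lies in the $L^2$ Sobolev space of order $2m$. Thus $h$ is $C^\infty$. As it is bi-Lipschitz, it is a $C^\infty$ diffeomorphism. \qed

\subsection{Proof of Theorem \ref{th:C}\eqref{it:sharp}}\label{sec:sharp}
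Replacing $a$ by $a^{-1}$ if necessary, we may assume that $\kappa:=\kappa(a)=\chi_{\max}/\beta>1$.

\smallskip
\noindent\emph{\textbf{Step 1}: A slowly varying observable.}
Let $\mathfrak w=\bigoplus_{\chi>\beta}\g_\chi$. Let $\mathcal F$ be the space of $\exp\mathfrak w$-invariant complex functions of mean zero in $L^2(\X)$. It is $a$-invariant, and it is nonzero by maximality of $\beta$. The elements of $\mathfrak w$ are $\mathrm{ad}$-nilpotent. By the Mautner phenomenon \cite{Mo2}, a vector of a unitary representation which is fixed by an $\Ad$-unipotent one-parameter subgroup is fixed by its normal closure. So $\mathcal F$ is $G$-invariant, and it contains a nonzero smooth function $\xi_0$.

Since $[\g_\beta,\g_\beta]\subset\mathfrak w$, the operators $\xi\mapsto\xi(\exp(Y)\,\cdot\,)$, $Y\in\g_\beta$, form a unitary representation of the vector group $\g_\beta$ on $\mathcal F$. It has no nonzero invariant vector, because $U_{\ge\beta}$ is ergodic. So the support of the spectral measure of $\xi_0$ contains a point $\eta_0\ne0$ of $\g_\beta^*$. As $A^*$ is expanding on $\g_\beta^*$, there is a closed ball $Q\not\ni0$ about $\eta_0$ whose images $(A^*)^nQ$, $n\ge0$, are pairwise disjoint.

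Apply to $\xi_0$ a smooth spectral multiplier which is supported in $Q$ and is nonzero at $\eta_0$. We obtain $0\ne\xi\in\mathcal F$ with spectrum in $Q$. The function $\xi$ is smooth, because it is an average of translates of $\xi_0$ against a Schwartz function on $\g_\beta$, and $\Ad(\exp Y)$ is polynomial in $Y\in\g_\beta$.

\smallskip
\noindent\emph{\textbf{Step 2}: A Weierstrass series.}
Let $Z\in\uu_\ell\otimes\mathbb C$ be an eigenvector of $A$, with eigenvalue $\zeta$. Thus $|\zeta|=e^{\kappa\beta}$. Put
\[
\psi=\sum_{n\ge0}\zeta^{-n-1}\,\xi\circ a^n,\qquad\text{so that}\qquad\zeta\psi-\psi\circ a=\xi .
\]
All derivatives of $\xi$ along $\g$ lie in $\mathcal F$, and so they are annihilated by $\mathfrak w$. Hence $\norm{\xi\circ a^n}_{C^m}\le C_{m,\epsilon}e^{nm(\beta+\epsilon)}$ for all $m$ and $\epsilon>0$. By interpolation, $\psi$ is $C^r$ for every $r<\kappa$.

The function $\xi\circ a^n$ has spectrum in $(A^*)^nQ$. So the spectral measure of $\psi$ gives mass $|\zeta|^{-2n-2}\norm{\xi}_{L^2}^2$ to this set, whose distance from the origin is at least $ce^{n\beta/2}$. Its high moments are therefore infinite, and $\psi$ is not smooth.

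\smallskip
\noindent\emph{\textbf{Step 3}: The perturbation.}
Let $w=\re(\psi Z):\X\to\uu_\ell$. After replacing $Z$ by $iZ$ if necessary, $w$ is not smooth. The algebra $\uu_\ell$ is abelian and contained in $\mathfrak w$, so $w$ is constant along the orbits of $\exp\uu_\ell$. Hence $H_t(x)=\exp(tw(x))x$ has inverse $H_{-t}$. It is a $C^r$ diffeomorphism for all $1\le r<\kappa$, and it is not smooth for small $t\ne0$. On the other hand,
\[
f_t(x):=H_t\,a\,H_t^{-1}(x)=\exp\big(t\,w(ax)-tAw(x)\big)\,ax=\exp\big(-t\re(\xi(x)Z)\big)\,ax .
\]
Thus $f_t$ is $a$ followed by the time-$t$ map of a smooth divergence-free vector field. It is a $\varrho$-preserving $C^\infty$ diffeomorphism, and $f_t\to a$ in $C^\infty$ as $t\to0$.

Finally, suppose that for some small $t\ne0$ a $C^\infty$ diffeomorphism $H$ conjugates $a$ to $f_t$. Then $q=H^{-1}H_t$ is $C^1$ and commutes with $a$, so $Dq\circ a=A\,Dq\,A^{-1}$. The matrix entries of $Dq$ span a finite-dimensional $a$-invariant subspace of $L^2(\X)$. Since $a$ is mixing, $Dq$ is a constant matrix $T$. Then $q(\exp(Y)x)=\exp(TY)q(x)$. So $q$ is smooth, and so is $H_t=Hq$, which is a contradiction. \qed

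\subsection{Proofs of Theorems \ref{th:A} and \ref{th:B}}
By \cite{GS} and Lemma \ref{le:nil}, Theorem \ref{th:C} applies, with $\kappa=\kappa(a)$ given by \eqref{eq:kappanil}. Part \eqref{it:boot} with $k=1$, together with part \eqref{it:sharp}, gives Theorem \ref{th:A}. The two parts also give Theorem \ref{th:B}, except when $r=\kappa\notin\NN$.

In that case we must find a non-smooth $C^\kappa$ conjugacy. Assume again that $\kappa=\chi_{\max}/\beta$, and choose $i$ with $\rho_{i,\max}=\beta$. Let $\xi$ be the character of the maximal toral factor given by a nonzero integral $m\in\ker p_i(A^*)$. By the proof of Lemma \ref{le:nil}, $m$ vanishes on $\mathfrak w$ but not on $\g_\beta$. So $\xi$ can be used in Section \ref{sec:sharp}, with $Q$ a single point.

The roots of $p_i$ are simple, so $|(A^*)^nm|\le Ce^{n\beta}$. Hence the $n$-th term of $\psi$ has $C^j$ norm at most $C_je^{n\beta(j-\kappa)}$. To compare the derivatives of $\psi$ of order $\lfloor\kappa\rfloor$ at two points at distance $\delta$, use this bound with $j=\lfloor\kappa\rfloor+1$ for the terms with $e^{-n\beta}\ge\delta$, and with $j=\lfloor\kappa\rfloor$ for the others. Both geometric sums are $O(\delta^{\kappa-\lfloor\kappa\rfloor})$. Hence $\psi$ is $C^\kappa$, and $H_t$ is a $C^\kappa$ conjugacy which is not smooth. \qed

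\subsection{Proof of Corollary \ref{cor:ss}}
The restriction of $L^2_0(G/\Gamma)$ to each simple factor of $G$ has a spectral gap; see \cite{KeS} and the references there. Hence smooth matrix coefficients decay exponentially in $\dist(g,e)$ \cite[Section 3]{KM}. Since $\norm{\Ad(g_0^n)}$ grows exponentially, $a$ is exponentially mixing. The fastest unstable and stable subgroups are nontrivial and $\Ad$-unipotent, so they are ergodic by Moore's theorem \cite{Mo1}. Thus $\kappa(a)=1$, and Theorem \ref{th:C}\eqref{it:boot} applies with $k=1$. \qed

\end{document}
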